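\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\RM}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\err}{err}

\title{Low-Error Low-Degree Tests of Linear Size\\ via Swap Coboundary Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The low-degree tests of Raz--Safra and Arora--Sudan remain sound when the acceptance probability is tiny. They apply to Reed--Muller codes, whose rate tends to zero over any fixed field. We construct codes of constant rate with the same kind of test.

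For every $k$ and every $\eps>0$ we give an explicit linear code of dimension at least $k$, length $k\cdot\poly(1/\eps)$ and distance $1-\eps$, over a field of size $\poly(1/\eps)$, with the multiplication property. The code comes with local views of size $\poly(1/\eps)$. For every word, the average agreement with the code on a view is within $\eps$ of the global agreement with the code. The length, the field size and the view size are optimal up to the exponents. The overhead in length does not depend on $k$, unlike in the almost-linear tests of Moshkovitz and Raz. The views are exponentially smaller than the $\exp(\poly(1/\eps))$ queries of the tester recently announced for codes on Kac--Moody--Steinberg (KMS) complexes.

We use a KMS complex whose dimension does not depend on $\eps$, and a code that is constant in all but two of its directions. Each coordinate then lies in many views, and counting them yields short lists that match locally. The swap coboundary expansion theorem of Dikstein, Oppenheim and Valentiner-Branth glues these lists together.
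\end{abstract}

\section{Introduction}
Low-degree tests are the algebraic core of probabilistically checkable proofs (PCPs). Their strongest form is due to Raz and Safra \cite{RS97} and to Arora and Sudan \cite{AS03}. It says that a function which is slightly correlated with a polynomial on a typical plane or line is about equally correlated with one global polynomial. This low-acceptance guarantee is what leads to PCPs with small error. Its price is length. For messages of length $k$, the derandomized test of Moshkovitz and Raz \cite{MR08} has size $k^{1+o(1)}$.

High-dimensional expanders suggest a way to remove this overhead. Dinur, Liu and Zhang \cite{DLZ25} defined sparse analogues of Reed--Muller codes on coset complexes. Dikstein, Oppenheim and Valentiner-Branth \cite{DOV26} proved that KMS complexes have polynomial swap coboundary expansion. They report that, in forthcoming work \cite{BDL26}, this gives a low-acceptance tester with $\exp(\poly(1/\eps))$ queries for a variant of these codes.

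In this work we construct a low-acceptance test whose size is linear in $k$ and whose parameters are all polynomial in $1/\eps$.

\subsection{Definitions and our results}
For words $f,F$ of the same length, $\agr(f,F)=1-\dist(f,F)$ is the fraction of positions in which they agree. For a code $C\subseteq\F^n$, let $\agr(f,C)=\max_{F\in C}\agr(f,F)$. A \emph{view} is a list $V$ of coordinates, with repetitions allowed. A \emph{table} assigns to every view $V$ a local codeword $P_V\in C|_V$.

Fix a distribution on views. The \emph{point-versus-view test} samples a view $V$ and a uniform position $z$ in it, and accepts if $P_V(z)=f(z)$. It makes one query to $f$ and one to the table. The best table is accepted with probability $\E_V\agr(f|_V,C|_V)$. In all our tests $z$ is uniform among the $n$ coordinates.

\begin{theorem}[Main]\label{thm:main}
There is an absolute constant $K$ such that the following holds for every $k\geq1$ and $\eps\in(0,1/2)$. In time $\poly(k,1/\eps)$ one can construct a field $\F$, linear codes
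\[C^{(1)}\subseteq C^{(2)}\subseteq\dots\subseteq C^{(M)}\subseteq\F^n,\qquad M=\lceil1/\eps\rceil,\]
and a distribution on at most $n$ views, with these properties. Here $C$ is any of the $M$ codes.
\begin{enumerate}
\item \emph{Size.} $\dim C\geq k$ and $n\leq k\eps^{-K}$. The field and the views have size at most $\eps^{-K}$.
\item \emph{Distance.} $C$ has relative distance at least $1-\eps$.
\item \emph{Multiplication.} If $a+b\leq M$, the coordinatewise product of a word of $C^{(a)}$ and a word of $C^{(b)}$ lies in $C^{(a+b)}$.
\item \emph{Local agreement is global agreement.} For every $f\in\F^n$,
\[\agr(f,C)\leq\E_V\agr(f|_V,C|_V)\leq\agr(f,C)+\eps.\]
\item \emph{List decoding.} For every $f\in\F^n$ and every table $P$ there is a list of at most $64/\eps^2$ codewords such that
\[\Pr\big[\text{the test accepts, and $P_V\neq F|_V$ for every $F$ in the list}\big]\leq\eps.\]
\end{enumerate}
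\end{theorem}

The error $\eps$ may be any function of $k$. For constant $\eps$ the codes have constant rate, alphabet and locality. For $\eps=1/\poly\log k$ they have quasilinear length.

For large $k$ the three bounds in the first item are optimal up to the value of $K$. Distance $1-\eps$ forces $n=\Omega(k/\eps)$ by the Singleton bound, and $|\F|=\Omega(1/\eps)$ by the Plotkin bound. A union bound then gives a word whose agreement with the code is $O(\sqrt\eps)$. This word agrees with a constant word in at least one position of each view, so some views must have size $\Omega(\eps^{-1/2})$. Our value of $K$ is enormous, and we do not try to optimize it.

\subsection{Applications of our theorem}
\paragraph{Testers that read a whole view.}
Consider the tester that reads $f|_V$ and accepts if it lies in $C|_V$. It makes $\poly(1/\eps)$ queries. By the fourth item, a word accepted with probability $\alpha$ has agreement at least $\alpha-\eps$ with a codeword. The tester of \cite{BDL26}, as described in \cite{DOV26}, uses $\exp(\poly(1/\eps))$ queries to get agreement $\eps^{O(1)}$ from acceptance probability $\eps$.

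\paragraph{The view-versus-view test.}
There is also an analogue of the plane-versus-plane test. Pick a coordinate $z$ and two independent views conditioned on the position $z$, and compare their entries at $z$. Suppose this accepts with probability at least $2\eps$. Define each $f(z)$ by consulting one random view through $z$. In expectation, the point-versus-view test then accepts with the same probability. By the fifth item, a single codeword coincides with the table on an $\eps^3/64$ fraction of the views.

\subsection{Proof overview}
\subsubsection{Setup: many views through each point}
The top faces of a $d$-dimensional KMS complex are the elements of a finite group $G$. Through each of them pass $d+1$ lines, one in each direction, and $d+1$ vertices, one of each color. A natural code asks for low degree on every line, and its natural views are the vertices. But the vertices of one color partition $G$. Hence any word that is a codeword on each of them separately passes the test with probability $1/(d+1)$. So $d$ must grow with $1/\eps$, and the views become exponentially large.

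We keep $d$ fixed and ask instead that codewords be \emph{constant} in all directions but two. This identifies coordinates, in such a way that each point lies in many views of a single color $c$. We impose the same constraints for left and for right multiplication in $G$.

\subsubsection{Lists by counting}
Call a face good if it has colors on both sides of $c$. After the identification, a good face is contained in every view adjacent to it. Each such view therefore proposes a local codeword for the face, and we keep the popular proposals.

Passing to a larger face shrinks both the set of views and the domain of the local codewords. For a good face these two effects are independent. The first preserves popularity, by spectral expansion. The second keeps distinct codewords distinct, by distance. So the lists of nested good faces are in bijection with high probability. This step uses neither a direct product test nor a low-acceptance test for polynomials, and its losses are polynomial in $\eps$.

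\subsubsection{Putting everything together}
The bijections form an almost-cocycle on the complex of $r$-faces. Apart from small errors, it fails only on faces that are not good, and these have measure $2^{-\Omega(r)}+O(r/d)$. This is far smaller than the swap coboundary expansion $\Omega(r^{-34})$ of \cite{DOV26}, already for constant $r$ and $d$. We can therefore choose one element from each list consistently. The result is a word that is close to a polynomial on most lines, and a high-acceptance test corrects it to a codeword.

Counting constraints says nothing about the rate at such low degrees. We twist the four families of constraints by different powers of the Frobenius map, and produce codewords by interpolation on an unramified cover of affine space.

\subsection{Related works}
Low-acceptance tests for Reed--Muller codes originate in \cite{RS97,AS03}. Their derandomization is studied in \cite{MR08} and, for lines, in \cite{HKKSS26}.

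Locally testable codes of constant rate, distance and locality were first constructed in \cite{DELLM22,PK22}. The codes of \cite{DLZ25} have the multiplication property, but their testability and constant rate were proved in disjoint ranges of the degree. Good locally testable codes with multiplication were recently obtained by Gay and Granha Jeronimo \cite{GJ26}, building on work of Li, Li, Han and Liu, and in \cite{Mat26} within the framework of \cite{DLZ25}. These results bound the rejection probability below by a constant times the distance, which is a high-acceptance guarantee. Other algebraic ways to beat constraint counting appear in \cite{KT26,TZ26}, and the latter also uses Frobenius identities. What is new here is the low-acceptance guarantee at linear size with polynomial parameters.

The plan of decoding local lists, matching them by permutations and applying coboundary expansion is due to \cite{GK23,DD24a,BM24}. It is applied to codes on KMS complexes in \cite{BDL26}. High-dimensional expanders of constant dimension are used in \cite{DDHS26} to build two-query PCPs of quasilinear length. We know these last two works only through their descriptions in \cite{DOV26,GJ26}.

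Section~\ref{sec:line} adapts the local correction argument of \cite{DELLM22}, with a penalty term as in \cite{DD24b} to make the constants independent of the degree. Section~\ref{sec:dim} uses the Lang map \cite{Lan56} and the Cartier operator, in the manner of Frobenius splitting arguments \cite{MR85}.

\subsection{Open questions}
Can the views be replaced by lines, as in \cite{AS03}? Can the exponent $K$ be made small? Finally, we have not turned the test into a PCP. It would be interesting to combine it with the method of \cite{GJ26}, aiming at two queries, error $\eps$ and length $n\log n\cdot\poly(1/\eps)$.

\subsection{Organization of this paper}
Section~\ref{sec:prelim} states the results we use and defines the codes. Section~\ref{sec:main} proves the main theorem from four ingredients. These are proved in Sections~\ref{sec:lists}--\ref{sec:dim}.

\section{Preliminaries}\label{sec:prelim}
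We write $[d]=\{0,\dots,d\}$. Probabilities, inner products and norms of functions on finite sets refer to the uniform measure unless stated otherwise.

\subsection{KMS complexes}
Let $p$ be a prime, $q=p^4$ and $\F=\F_q$. Let $\varphi\in\F[t]$ be irreducible of degree at least two, and let $G=\mathrm{SL}_{d+1}(\F[t]/(\varphi))$. With $E_{i,j}$ the matrix units, put
\[U_i=\{1+\xi E_{i,i+1}:\xi\in\F\}\quad(1\leq i\leq d),\qquad U_0=\{1+\xi tE_{d+1,1}:\xi\in\F\}.\]
For $I\subseteq[d]$ let $U_I=\langle U_i:i\in I\rangle$ and $H_I=U_{[d]\setminus I}$, and write $H_i=H_{\{i\}}$. Then $U_{[d]}=G$ and $U_I\cap U_J=U_{I\cap J}$ \cite{GV25}. The groups $U_i$ and $U_j$ commute unless $i-j\equiv\pm1\pmod{d+1}$.

The \emph{KMS complex} $X$ has the cosets $gH_I$ as its faces of \emph{color} $I$. The vertices of the \emph{faces complex} $Y=F^rX$ are the faces whose color has size $r+1$. A random edge or triangle of $Y$ is obtained from a uniform $g\in G$ and two or three uniformly random disjoint colors $I_j$ of size $r+1$, by taking the cosets $gH_{I_j}$.

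\subsection{Previous results on KMS complexes}
Let $\Pi_I$ be the operator that averages a function on $G$ over the cosets $gU_I$.

\begin{theorem}[{\cite{GV25,DD19}; see also \cite[Section 3.2]{DOV26}}]\label{thm:spec}
There is $\lambda=O_d(q^{-1/2})$ such that $\|\Pi_I\Pi_J-\Pi_{I\cup J}\|\leq\lambda$ for all $I,J\subseteq[d]$.
\end{theorem}

This is the usual bound on the walk between two disjoint colors in a link. The same bound holds on $G^2$ for the operators $\Pi_I\otimes\Pi_J$, and on each coset of $U_{I\cup I'}\times U_{J\cup J'}$ separately. We use two consequences.

First, let $\phi,\phi'$ map $G^2$ to any set, and be constant on the cosets of $U_I\times U_J$ and of $U_{I'}\times U_{J'}$ respectively. Let $u$ be uniform in $U_{I\cup I'}\times U_{J\cup J'}$. Applying the bound to the level sets and using Cauchy--Schwarz gives
\begin{equation}\label{eq:mix}
\Pr_\omega[\phi(\omega)=\phi'(\omega)]\leq\Pr_{\omega,u}[\phi(\omega u)=\phi'(\omega)]+\lambda.
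\end{equation}

Second, the nontrivial eigenvalues of the walk on $Y$ have absolute value at most $\max\{\lambda,\frac{r+1}{d-r}\}$. Indeed, on functions of the color it is the Kneser walk, and on their orthogonal complement Theorem~\ref{thm:spec} applies. This maximum will be at most $1/2$. Applying the eigenvalue bound to level sets, we get the following for $Y$, and also for the walk on pairs of vertices of $Y$ that moves both coordinates:
\begin{equation}\label{eq:const}
\parbox{0.82\textwidth}{a map that differs across a random edge with probability at most $\eta$ takes a single value with probability at least $1-2\eta$.}
\end{equation}

\begin{theorem}[{\cite[Theorem 1.1]{DOV26}}]\label{thm:swap}
For every $r$ there is $\beta=\Omega(r^{-34})$ such that the following holds if $d$ is large in terms of $r$, $q$ is large in terms of $r$ and $d$, and $1\leq\ell<p$. Suppose each vertex of $Y$ carries a set of size $\ell$ and each edge carries a bijection between the two sets. Suppose the composition around a random triangle is nontrivial with probability $\eta$. Then the sets can be enumerated by $\{1,\dots,\ell\}$ so that the bijection on a random edge preserves the enumeration with probability at least $1-\eta/\beta$.
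\end{theorem}

\subsection{Classical low-degree tests}
Let $\RM$ be the space of polynomial functions of total degree at most $D$ on $\F^d$.

\begin{theorem}\label{thm:classical}
There is an absolute constant $\eta_0>0$ such that the following hold for $D\leq\eta_0q$ and every $d$.
\begin{enumerate}
\item \textup{\cite{FS95}} If $f:\F^d\to\F$ has expected distance $e$ from degree $D$ on a random line, then $\dist(f,\RM)\leq e/\eta_0$.
\item \textup{\cite{PS94}} Let $f_1,f_2:\F^2\to\F$, where $f_i$ has degree at most $D$ in the $i$-th variable. If $\dist(f_1,f_2)\leq\eta_0$, then some polynomial of degree at most $D$ in each variable is within distance $1/10$ of both.
\end{enumerate}
\end{theorem}

\subsection{The codes and their views}
Let $\Theta=\{2,\dots,d\}$ and $T=U_\Theta$. This is the upper unitriangular group over $\F$ on the last $d$ coordinates. For $x\in\F^d$ put
\[a_0(x)=1+\sum_{i=1}^dx_iE_{1,i+1},\qquad a_1(x)=1+t\sum_{i=1}^dx_iE_{i+1,1}.\]
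For $j=0,1$ we have $H_j=a_j(\F^d)\rtimes T$, and conjugation by $T$ is linear in $x$. The subgroup $U_{1-j}$ is a coordinate axis of $a_j(\F^d)$. Its $T$-conjugates are all the lines through the origin on which that coordinate is nonzero. Define
\[b_j(x)=a_{j\bmod2}\big(x_1^{p^j},\dots,x_d^{p^j}\big)\qquad(j=0,1,2,3).\]
The \emph{blocks} through $z\in G$, of types $0,1,2,3$, are the four maps $\F^d\to G$
\[x\mapsto zb_0(x),\qquad x\mapsto zb_1(x),\qquad x\mapsto b_2(x)z,\qquad x\mapsto b_3(x)z.\]
A function $F$ on $G$ is \emph{bi-invariant} if $F(uzu')=F(z)$ for all $u,u'\in T$.

\begin{definition}
The code $C_D\subseteq\F^G$ consists of the bi-invariant functions whose restriction to every block lies in $\RM$.
\end{definition}

The product of a word of $C_D$ and a word of $C_{D'}$ lies in $C_{D+D'}$. Write $C=C_D$ and $\rho=D/q$. Throughout the analysis we assume
\begin{equation}\label{eq:standing}
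20dp^3\leq D\leq\rho_0q,
\end{equation}
where $\rho_0>0$ is sufficiently small in terms of the constants $r$ and $d$. Thus $p\geq20d/\rho$ is large, and $\lambda\leq\rho$.

To treat the two sides together, define $\pi:G^2\to G$ by $\pi(g,g')=g^{-1}g'$. A \emph{cell} of color $(I,J)$ is a coset $s=\omega(H_I\times H_J)$ in $G^2$, that is, a pair of faces of $X$. Its image $\pi(s)$ is a double coset, and $\pi$ maps the uniform measure on $s$ to the uniform measure on $\pi(s)$. We write $F|_s$ for the restriction of $F$ to $\pi(s)$. The group $G$ acts on cells by diagonal left multiplication, and $\pi(hs)=\pi(s)$.

\begin{lemma}\label{lem:distance}
Let $F\in C$ and let $s$ be a cell of any color, possibly $s=G^2$. If $F|_s\neq0$, then $F$ vanishes on at most an $8\rho$ fraction of $\pi(s)$.
\end{lemma}
\begin{proof}
Fix $g$ and consider $g'\mapsto F(g^{-1}g')$ on a coset of $U_A$. Suppose its support $S$ has density $\mu>0$. Start at a random point of $S$, and multiply it in turn by random elements of $U_{A\cap\Theta}$, $U_{A\cap\{0\}}$ and $U_{A\cap\{1\}}$. The first step stays in $S$. Each of the other two leaves $S$ with probability at most $\rho$. The three-step walk is within $2\lambda$ of $\Pi_A$, so $1-2\rho\leq\mu+2\lambda$. Hence $\mu\geq1-4\rho$. The same holds with the coordinates exchanged, so the support of $F|_s$ has density at least $(1-4\rho)^2$.
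\end{proof}

Fix $c=\lfloor d/2\rfloor$ and write $v(\omega)=\omega(H_c\times H_c)$. The \emph{view} of such a cell $v$ is the list $(\pi(\omega u))_{\omega\in v,\,u\in T^2}$. Up to order it depends only on $\pi(v)$, so there are at most $|G|$ views. Each has size at most $q^{2d(d+1)}$. The test chooses uniform $\omega\in G^2$ and $u\in T^2$, and compares $f$ with the entry of $v(\omega)$ at $z=\pi(\omega u)$.

We extend each table entry arbitrarily to a codeword. So a table is a family $P_v\in C$ with $P_{hv}=P_v$ for all $h\in G$. By bi-invariance, $P_v$ equals a codeword $F$ on the view if and only if $P_v|_v=F|_v$. A \emph{partial table} may also have erased entries, on which the test rejects.

\section{Proof of the Main Theorem}\label{sec:main}
We prove the following form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:technical}
There are absolute constants $d$ and $K_*$ such that the following holds for all $p$ and $\varphi$. Let $20dp^3\leq D<q$ and $K_*(D/q)^{1/18}\leq\eps<1$. Then $\dim C_D\geq q^{-d(d+3)}|G|$, and $C_D$ satisfies items 2, 4 and 5 of Theorem~\ref{thm:main}.
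\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a prime $p=\eps^{-O(1)}$ with $K_*(20dM/p)^{1/18}\leq\eps$. Let $C^{(a)}=C_D$ for $D=20adp^3$. Take the least $\deg\varphi\geq2$ for which $q^{-d(d+3)}|G|\geq k$. Increasing $\deg\varphi$ by one multiplies $|G|$ by $q^{O(d^2)}$, so $n=|G|\leq kq^{O(d^2)}$. The polynomial $\varphi$, the constraints and the views can all be found by enumeration in time $\poly(n)$.
\end{proof}

\paragraph{Roadmap.}
Taking $K_*$ large, we may assume \eqref{eq:standing}. The distance then follows from Lemma~\ref{lem:distance}. The soundness of the test will follow from this statement.

\begin{proposition}\label{prop:core}
For suitable absolute constants $r,d,K'$, let $\alpha\geq K'\rho^{1/18}$. Suppose a word $f$ and a partial table $P$ are accepted with probability at least $\alpha$. Then there is $F^*\in C$ such that, with probability at least $\alpha^2/16$, the entry $P_v$ is not erased and $P_v|_v=F^*|_v$.
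\end{proposition}

We prove it in three steps. We attach matching lists to cells, glue the lists into a word, and correct this word to a codeword. A fourth, independent step bounds the dimension.

\subsection{Step 1: Lists on good cells}
A color $I$ is \emph{good} if it avoids $0,1,c$ and meets both $\{2,\dots,c-1\}$ and $\{c+1,\dots,d\}$. A union of good colors is good. For $d\geq30$, a random color of size $r+1$ fails to be good with probability at most
\[\zeta=\frac{3(r+1)}{d+1}+2\cdot0.6^{\,r+1}.\]
A cell is good if both its colors are good. For a good cell $s$ and $w\in C|_s$, define
\[\mu_s(w)=\Pr_{\omega\in s}\big[P_{v(\omega)}\text{ is not erased and }P_{v(\omega)}|_s=w\big].\]
Given a threshold $\theta$, the \emph{list} of $s$ is $L_s=\{w:\mu_s(w)\geq\theta\}$. Note that $L_{hs}=L_s$ for $h\in G$.

\begin{lemma}[List matching]\label{lem:lists}
Assume the hypothesis of Proposition~\ref{prop:core}, with $K'$ large in terms of $r$ and $d$. There are $\theta\in[\alpha^2/8,\alpha^2/4]$ and $1\leq\ell<p$ with the following properties.
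\begin{enumerate}
\item For good $I,J$ of size $r+1$, a random cell $s$ of color $(I,J)$ has $|L_s|=\ell$ with probability at least $1-\zeta$.
\item Let $I\subseteq I'$ and $J\subseteq J'$ be good. Let $s\supseteq s'$ be the cells of colors $(I,J)$ and $(I',J')$ through a random point. With probability at least $1-\zeta$, restriction is a bijection from $L_s$ to $L_{s'}$.
\end{enumerate}
\end{lemma}

\subsection{Step 2: Gluing the lists}
\begin{lemma}[Gluing]\label{lem:glue}
There is an absolute constant $K_2$ such that the following holds. Assume the conclusion of Lemma~\ref{lem:lists}, and suppose $\eta_*=K_2\zeta/\beta^2+\lambda$ is less than $1$. Then there are good colors $I,J$, a word $w_s\in C|_s$ for each cell $s$ of color $(I,J)$, and a bi-invariant $F:G\to\F$, such that
\[\Pr_s[w_s\in L_s]\geq1-\eta_*\qquad\text{and}\qquad\Pr_{s,\ \omega\in s}\big[w_s(\pi\omega)=F(\pi\omega)\big]\geq1-\eta_*.\]
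\end{lemma}

\subsection{Step 3: The line test}
For a bi-invariant $F$ and a type $j$, consider the expected distance of $F$ from degree $D$ on a random line in a random block of type $j$. Let $\err(F)$ be the largest of these four numbers.

\begin{proposition}\label{prop:line}
There is a constant $K_1$, independent of $r$ and $d$, such that $\dist(F,C)\leq K_1\err(F)$ for every bi-invariant $F$.
\end{proposition}

\subsection{Step 4: The dimension}
\begin{proposition}\label{prop:dim}
If $D\geq20dp^3$, then $\dim C_D\geq q^{-d(d+3)}|G|$.
\end{proposition}

\subsection{Proof of the main theorem}
We now fix the constants. Since $\beta=\Omega(r^{-34})$, we can make $\zeta/\beta^2$ as small as we like by taking $r$ large and then $d$ large. Choose $r$, then $d$, then $\rho_0$, so that Theorem~\ref{thm:swap} and \eqref{eq:const} apply and
\[\eta_*+K_1(\eta_*+1/q)\leq1/20.\]
Then choose $K'$, and finally $K_*\geq2K'$. None of these choices depends on $\eps$.

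\begin{proof}[Proof of Proposition~\ref{prop:core}]
Apply Lemmas~\ref{lem:lists} and~\ref{lem:glue}. Let $(g,g')$ be uniform, let $s$ be its cell of color $(I,J)$, and let $z=g^{-1}g'$. Since $0,1\notin J$, the set $\{g\}\times g'U_i$ lies in $s$ for $i=0,1$. Its image $zU_i$ is a line in a block of type $1-i$, and $w_s$ has degree at most $D$ on it. So $F$ has expected distance at most $\eta_*$ from degree $D$ on $zU_i$.

For $u\in T$, the values of $F$ on the line $zuU_iu^{-1}$ are its values on $zuU_i$. For uniform $u$, the direction of this line is uniform among all but a $1/q$ fraction of the directions in the block. The blocks of types $2$ and $3$ are handled in the same way, using $0,1\notin I$. Hence $\err(F)\leq\eta_*+1/q$.

Proposition~\ref{prop:line} gives $F^*\in C$ with $\Pr[w_s(\pi\omega)\neq F^*(\pi\omega)]\leq1/20$. By Lemma~\ref{lem:distance}, $w_s=F^*|_s$ for at least $9/10$ of the cells. So $F^*|_s\in L_s$ for at least $3/4$ of them. By the definition of the lists, with probability at least $3\theta/4$ over $\omega$, the entry $P_{v(\omega)}$ is not erased and agrees with $F^*$ at $\pi\omega$.

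Conditioned on $v(\omega)=v$, the point $\omega$ is uniform in $v$. So by Lemma~\ref{lem:distance}, the entries with $P_v|_v\neq F^*|_v$ contribute at most $8\rho$ to this probability. The other entries have measure at least $3\theta/4-8\rho\geq\alpha^2/16$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
The dimension bound is Proposition~\ref{prop:dim}. Put $\alpha=\eps/2$ and take any word $f$ and any table. While the acceptance probability is at least $\alpha$, apply Proposition~\ref{prop:core} and erase the entries that coincide with the codeword it provides. This stops after $m\leq16/\alpha^2$ rounds. It produces codewords $F_1,\dots,F_m$ and disjoint sets $W_1,\dots,W_m$ of erased cells. The remaining entries contribute less than $\alpha$ to the acceptance probability, which proves item 5.

We have $([d]\setminus\{c\})\cup\Theta=[d]$. So Theorem~\ref{thm:spec} gives
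\[\Pr_{\omega,u}\big[v(\omega)\in W_i\text{ and }F_i(\pi(\omega u))=f(\pi(\omega u))\big]\leq\Pr[W_i]\agr(f,F_i)+\lambda.\]
Summing over $i$, the original table is accepted with probability at most
\[\alpha+\agr(f,C)+m\lambda\leq\agr(f,C)+\eps.\]
This is the upper bound in item 4. The lower bound holds because the tested coordinate is uniform.
\end{proof}

\section{The list matching lemma}\label{sec:lists}
In this section we prove Lemma~\ref{lem:lists}. The next claim is the reason for the definition of a good color.

\begin{claim}\label{claim:split}
Let $s=\omega_0(H_I\times H_J)$ be a good cell. There is a direct product decomposition $H_I\times H_J=N\times N'$ with the following properties. For $\omega=\omega_0nn'$, the coset $\omega T^2$ depends only on $n$, and $v(\omega)$ depends only on $n'$. For all $I'\supseteq I$ and $J'\supseteq J$, the group $H_{I'}\times H_{J'}$ is the product of a subgroup of $N$ and a subgroup of $N'$.
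\end{claim}
\begin{proof}
It suffices to treat one coordinate. Let $a<c<b$, where $a$ and $b$ are consecutive elements of $I$. Put $B=\{a+1,\dots,b-1\}$ and $A=[d]\setminus(I\cup B)$. No element of $A$ is cyclically adjacent to an element of $B$. Hence $H_I=U_A\times U_B$, and $H_{I'}=U_{A\setminus I'}\times U_{B\setminus I'}$. Moreover $U_B\leq T$ since $B\subseteq\Theta$, and $U_A\leq H_c$ since $c\in B$.
\end{proof}

Norms of the vectors $\mu_s$ below are taken with respect to counting measure.

\paragraph{Popular words exist.}
Fix good colors, and let $s$ be the cell through the point $\omega$ chosen by the test. By the claim, $v(\omega)$ and the tested coordinate $z$ are independent given $s$. Also $z$ lies in the double coset $TyT$ of a uniform point $y\in\pi(s)$. Words of $C|_s$ can be evaluated at $z$ by bi-invariance, and so
\[\alpha\leq\E_{s,z}\,\mu_s\{w:w(z)=f(z)\}.\]
We square this and apply Jensen's inequality. By Lemma~\ref{lem:distance}, two distinct words of $C|_s$ agree at $z$ with probability at most $8\rho$. Therefore
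\begin{equation}\label{eq:popular}
\alpha^2\leq\E_s\|\mu_s\|_2^2+8\rho\leq\E_s\max_w\mu_s(w)+8\rho.
\end{equation}

\paragraph{Passing to a smaller cell.}
Fix a good cell $s$ of color $(I,J)$, and let $s'\subseteq s$ be a random cell of good color $(I',J')$. For $w\in C|_s$ let
\[\nu(w)=\Pr_{\omega\in s'}\big[P_{v(\omega)}\text{ is not erased and }P_{v(\omega)}|_s=w\big].\]
Thus $\mu_{s'}$ is the image of $\nu$ under the restriction map $C|_s\to C|_{s'}$.

The event in this definition is a subset of $s$ of density $\mu_s(w)$. It is a union of cosets of $H_{I\cup\{c\}}\times H_{J\cup\{c\}}$. Since $c\notin I'\cup J'$, Theorem~\ref{thm:spec} gives $\E_{s'}(\nu(w)-\mu_s(w))^2\leq\lambda^2\mu_s(w)$. Summing over $w$,
\begin{equation}\label{eq:sample}
\E_{s'}\|\nu-\mu_s\|_2^2\leq\lambda^2.
\end{equation}

By the claim, $s'$ is determined by a random coset in $N$ and an independent random coset in $N'$. The vector $\nu$ depends only on the second. The set $s'T^2$ depends only on the first. So even given $\nu$, two distinct words of $C|_s$ have the same restriction to $s'$ with probability at most $8\rho$. Let
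\[\chi=\sum_{w\neq w',\ w|_{s'}=w'|_{s'}}\nu(w)\nu(w').\]
We have shown that
\begin{equation}\label{eq:collide}
\E_{s'}\chi\leq8\rho.
\end{equation}

\paragraph{The bijection.}
Put $\xi=\rho^{1/3}$. For large $K'$ we have $\xi\leq\alpha^2/32$. Suppose that $\|\nu-\mu_s\|_\infty\leq\xi$, that $\chi\leq\xi^2$, and that no value of $\mu_s$ lies in $[\theta-2\xi,\theta+2\xi]$. We show that restriction is a bijection from $L_s$ to $L_{s'}$.

Consider a fiber of the restriction map, with total $\nu$-mass $m$ and largest atom $m^*$. Then $(m-m^*)^2\leq m(m-m^*)\leq\chi$, so $m-m^*\leq\xi$.

If $w\in L_s$, then $\mu_s(w)>\theta+2\xi$ and so $\nu(w)>\theta$. Hence $w|_{s'}\in L_{s'}$. Two such words in one fiber would give $m-m^*>\theta>\xi$, so the map is injective. Conversely, a fiber of mass at least $\theta$ contains a word $w$ with $\nu(w)\geq\theta-\xi$. Then $\mu_s(w)\geq\theta-2\xi$, and therefore $w\in L_s$.

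It remains to choose $\theta$. Let it be uniform in $[\alpha^2/8,\alpha^2/4]$. At most $16/\alpha^2$ words have $\mu_s(w)\geq\alpha^2/16$, and each of these values is within $2\xi$ of $\theta$ with probability at most $32\xi/\alpha^2$. There are at most $4^{d+1}$ colors $(I,J)$. So we can fix $\theta$ such that, for each good color, the condition on the values of $\mu_s$ fails on an $O_d(\xi/\alpha^4)$ fraction of the cells. Combine this with \eqref{eq:sample}, \eqref{eq:collide} and Markov's inequality. Restriction is then a bijection except with probability
\[\eta_1=O_d(\rho^{1/3}/\alpha^4)=O_d(\alpha^2/K'^6).\]
For large $K'$ we have $2\eta_1+\lambda\leq\min\{\zeta,\alpha^2/4\}$. This proves the second item.

\paragraph{The size of the lists.}
Let $I,I',J,J'$ be good colors of size $r+1$, with $I\cap I'=J\cap J'=\emptyset$. Consider the cells of colors $(I,J)$ and $(I',J')$ through a random point. Except with probability $2\eta_1$, both their lists are in bijection with the list of their intersection.

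By \eqref{eq:mix}, \emph{independent} random cells of these two colors have lists of equal size with probability at least $1-2\eta_1-\lambda$. So for each of the two colors, the size takes one value with at least this probability, and the two values are the same. Any two good colors of size $r+1$ are disjoint from a third one. Hence this value $\ell$ does not depend on the color.

By \eqref{eq:popular}, the list is nonempty with probability at least $\alpha^2-8\rho-\theta>\alpha^2/4$. So $\ell\geq1$. Finally, $\ell\leq8/\alpha^2\leq1/\rho<p$. This proves the first item. \qed

\section{The gluing lemma}\label{sec:glue}
In this section we prove Lemma~\ref{lem:glue}. All implied constants are absolute. We may take $K_2$ large, so we may assume that $\zeta/\beta^2$ is smaller than any given absolute constant.

We regard a pair $(\sigma,\tau)$ of vertices of $Y$ as a cell. A \emph{horizontal edge} joins $(\sigma,\tau)$ to $(\sigma,\tau')$, where $\tau\tau'$ is an edge of $Y$. Horizontal triangles are defined in the same way, and vertical edges and triangles by exchanging the coordinates. A \emph{square} is a product of two edges of $Y$. All of these are sampled from the product distribution.

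Call a cell \emph{regular} if it is good and its list has size $\ell$. For the other cells, replace the list by the dummy set $\{1,\dots,\ell\}$. Call an edge $ss'$ \emph{regular} if both ends are regular and both restriction maps to the list of $s\cap s'$ are bijections. Such an edge carries the induced bijection $L_s\to L_{s'}$. Put arbitrary bijections on all other edges.

Consider a triangle or a square whose edges are regular. Suppose the list of each of its corners restricts bijectively to the list of the intersection of all its corners. Restriction maps compose, so the bijections around it compose to the identity. By Lemma~\ref{lem:lists}, there is therefore $\eta=O(\zeta)$ that bounds two probabilities. One is that a random edge is not regular. The other is that a random triangle or square has a nontrivial composition.

\paragraph{Enumerating the lists.}
For each $\sigma$, apply Theorem~\ref{thm:swap} in the horizontal direction. This enumerates all lists so that a random horizontal edge preserves the enumeration except with probability $\eta/\beta$.

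Now let $e=\sigma\sigma'$ be an edge of $Y$. In these enumerations, the vertical edge over $e$ and $\tau$ carries a permutation $\psi_e(\tau)$. We have $\psi_e(\tau)=\psi_e(\tau')$ whenever the square $e\times\tau\tau'$ is trivial and its two horizontal edges preserve the enumeration. This fails with probability at most $3\eta/\beta$. By \eqref{eq:const} there are permutations $\psi_e$, inverted when $e$ is reversed, with
\[\Pr_{e,\tau}[\psi_e(\tau)\neq\psi_e]\leq6\eta/\beta.\]
The composition of the $\psi_e$ around a random triangle of $Y$ is nontrivial with probability at most $\eta+18\eta/\beta$. Apply Theorem~\ref{thm:swap} to them. This gives a permutation for each $\sigma$, by which we renumber all the lists $L_{(\sigma,\tau)}$. Renumbering does not affect the horizontal edges.

We now have enumerations $\gamma_s:\{1,\dots,\ell\}\to L_s$. Call an edge \emph{sound} if it is regular and preserves them. A random horizontal or vertical edge is sound except with probability $\eta_2=O(\zeta/\beta^2)$.

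\paragraph{The enumeration is almost invariant under $G$.}
For $h\in G$ let $\psi_h(s)=\gamma_{hs}^{-1}\gamma_s$. This is defined because $L_{hs}=L_s$. If an edge and its translate by $h$ are both sound, then $\psi_h$ has the same value at the two ends of the edge. So $\psi_h$ differs across a horizontal step followed by a vertical step with probability at most $4\eta_2$. By \eqref{eq:const}, it equals a fixed permutation $\psi_h^*$ with probability at least $1-8\eta_2$.

We have $\psi_{hh'}(s)=\psi_h(h's)\psi_{h'}(s)$ and $24\eta_2<1$. Hence $h\mapsto\psi_h^*$ is a homomorphism from $G$ to the symmetric group on $\ell$ letters. It is trivial, since $G$ is generated by elements of prime order $p>\ell$. Thus
\begin{equation}\label{eq:invariant}
\Pr_s[\gamma_{hs}\neq\gamma_s]\leq8\eta_2\qquad\text{for every }h\in G.
\end{equation}

\paragraph{Defining the word.}
Let $w_s=\gamma_s(1)$ if $s$ is regular, and $w_s=0$ otherwise. Sample uniform $\omega\in G^2$ and $h\in G$, and two random pairs of disjoint colors $(I,I')$ and $(J,J')$ of size $r+1$. Let $s,s'',s'$ be the cells through $\omega$ of colors $(I,J)$, $(I,J')$ and $(I',J')$.

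With probability at least $1-10\eta_2$, the edges $ss''$ and $s''s'$ are sound and $\gamma_{hs}=\gamma_s$. Fix the four colors so that this bound still holds. They are then good, and $w_s\in L_s$ with probability at least $1-10\eta_2$. Define
\[\Phi(\omega)=w_s(\pi\omega),\qquad\Phi'(\omega)=w_{s'}(\pi\omega).\]
With probability at least $1-10\eta_2$ we have $\Phi(h\omega)=\Phi(\omega)=\Phi'(\omega)$.

Codewords are bi-invariant. So $\Phi$ is constant on the cosets of $U_{\Theta\setminus I}\times U_{\Theta\setminus J}$, and $\Phi'$ is constant on the cosets of $U_{\Theta\setminus I'}\times U_{\Theta\setminus J'}$. Since the colors are disjoint, \eqref{eq:mix} applies with $u$ uniform in $T^2$. It gives $\Pr[\Phi(\omega u)\neq\Phi'(\omega)]\leq10\eta_2+\lambda$. Therefore
\[\Pr_{\omega,h,u}[\Phi(h\omega u)\neq\Phi(\omega)]\leq30\eta_2+\lambda.\]
The sets $G\omega T^2$ are exactly the preimages under $\pi$ of the double cosets $TzT$. On each double coset, let $F$ be the most frequent value of $\Phi$ on its preimage. The largest atom of a distribution is at least its collision probability. So $\Pr[\Phi(\omega)\neq F(\pi\omega)]\leq30\eta_2+\lambda$, as required. \qed

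\section{The line test}\label{sec:line}
In this section we prove Proposition~\ref{prop:line}. All constants are independent of $r$ and $d$. We first extend the bivariate test to Reed--Muller codes.

\begin{lemma}\label{lem:tensor}
There is an absolute constant $K_0$ such that the following holds. Let $f_1,f_2:\F^d\times\F^d\to\F$ be at distance $\eta$. Suppose every row $f_1(\cdot,y)$ and every column $f_2(x,\cdot)$ lies in $\RM$. Then some $w\in\RM\otimes\RM$ satisfies
\[\Pr_y[w(\cdot,y)\neq f_1(\cdot,y)]+\Pr_x[w(x,\cdot)\neq f_2(x,\cdot)]\leq K_0\eta.\]
If $f_1$ is invariant under a group of maps that act affinely on $x$ and on $y$ separately, then $w$ can be taken invariant too.
\end{lemma}
\begin{proof}
If $\eta>\min\{\eta_0/2,1/1000\}$, take $w=0$. Otherwise, call $x$ \emph{light} if $f_1(x,\cdot)$ and $f_2(x,\cdot)$ are at distance at most $1/100$. Define light $y$ in the same way. On each side, at most a $100\eta$ fraction is not light.

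Fix light $x$ and $y$, and take random lines $L\ni x$ and $L'\ni y$. The expected distance between $f_1$ and $f_2$ is at most $\eta+2/q$ on $L\times L'$. It is at most $1/100+1/q$ on each of $L\times\{y\}$ and $\{x\}\times L'$. By Markov's inequality, some choice of lines makes these three distances at most $\eta_0$, $1/10$ and $1/10$.

Let $w'$ be the polynomial on $L\times L'$ given by Theorem~\ref{thm:classical}. It differs from $f_2$ on at most $1/5$ of the columns. So it agrees with $f_1$ on at least $7/10$ of $L\times\{y\}$, and hence on all of it. Similarly it agrees with $f_2$ on $\{x\}\times L'$. Thus $f_1(x,y)=f_2(x,y)$ for all light $x$ and $y$.

The light points on the two sides have density at least $9/10$, so they contain information sets $S$ and $S'$ for $\RM$. Let $w\in\RM\otimes\RM$ agree with $f_1$ on $S\times S'$. Then $w$ and $f_1$ have the same rows for $y\in S'$. So for light $x$, the columns $w(x,\cdot)$ and $f_2(x,\cdot)$ agree on $S'$, and are equal. In turn, $w(\cdot,y)=f_1(\cdot,y)$ for all light $y$. This gives the bound $200\eta$.

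Finally, $w$ is the only word of $\RM\otimes\RM$ within distance $1/10$ of $f_1$. So it has every symmetry of $f_1$ that preserves $\RM\otimes\RM$.
\end{proof}

For $i,j\in\{0,1\}$, a \emph{grid} of type $(i,j)$ is a double coset $H_izH_j$. We parametrize it by $(x,y)\mapsto b_{2+i}(x)\,z\,b_j(y)$. The bi-invariant functions on the grid correspond to the functions of $(x,y)$ that are invariant under the stabilizer of $z$ in $H_i\times H_j$. This stabilizer acts affinely on $x$ and on $y$, and the correspondence preserves distances. So Lemma~\ref{lem:tensor} applies to bi-invariant functions on a grid, and returns a bi-invariant function.

An \emph{assignment} consists of four bi-invariant functions $w_{ij}$ on $G$, where $w_{ij}$ lies in $\RM$ on all blocks of types $2+i$ and $j$. Let $l_i(z)$ be the indicator that $w_{i0}\neq w_{i1}$ somewhere on $H_iz$. Let $m_j(z)$ be the indicator that $w_{0j}\neq w_{1j}$ somewhere on $zH_j$. Put
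\[\Delta(w)=\E[l_0+l_1+m_0+m_1].\]
If $\Delta(w)=0$, the four functions coincide and form a codeword.

\begin{proof}[Proof of Proposition~\ref{prop:line}]
Let $e=\err(F)$. We may assume that $e$ is below a small absolute constant. For each type $j$, define $F^{(j)}$ on each block of that type to be the unique word of $\RM$ within distance $1/4$ of $F$, or zero if there is none. This function is bi-invariant. By Theorem~\ref{thm:classical}, $\dist(F,F^{(j)})=O(e)$.

Apply Lemma~\ref{lem:tensor} to $F^{(2+i)}$ and $F^{(j)}$ on every grid of type $(i,j)$. This gives an assignment $w^0$ with $\Delta(w^0)=O(e)$ and $\dist(F,w^0_{00})=O(e)$. Now let $w$ be an assignment that minimizes
\[\Delta(w)+\frac1{10}\sum_{i,j}\Pr_z\big[w_{ij}\neq w^0_{ij}\text{ somewhere on }H_izH_j\big].\]
Comparing with $w^0$ gives $\Delta(w)=O(e)$ and $\dist(F,w_{00})=O(e)$. It remains to show that $\Delta(w)=0$. From now on, $l_i$ and $m_j$ refer to $w$.

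Let $A_i$ average over the cosets $H_iz$, and let $B_j$ average over the cosets $zH_j$. These projections satisfy $A_iB_j=B_jA_i$, $A_il_i=l_i$ and $B_jm_j=m_j$. By Theorem~\ref{thm:spec}, both $A_0A_1$ and $B_0B_1$ are within $\lambda$ of the global average.

Fix a grid of type $(i,j)$. Apply Lemma~\ref{lem:tensor} there to $f_1=w_{i,1-j}$ and $f_2=w_{1-i,j}$. Wherever these differ, one of them differs from $w_{1-i,1-j}$, so $l_{1-i}+m_{1-j}\geq1$. Replacing $w_{ij}$ on the grid by the resulting word changes only $l_i$ and $m_j$, and only on that grid. By minimality,
\begin{equation}\label{eq:minimal}
A_iB_j(l_i+m_j)\leq\tfrac1{10}+K_0\,A_iB_j(l_{1-i}+m_{1-j}).
\end{equation}

Let $\mu$ be the largest of the four means $\E l_i$, $\E m_j$. The argument is symmetric in the two sides, so assume $\mu=\E l_i$. If $l_i(z)=1$, then $w_{i0}\neq w_{i1}$ on at least a $1-\rho$ fraction of $H_iz$. At each such point $l_{1-i}+m_0+m_1\geq1$. Since $A_im_j=A_iB_jm_j$, inequality \eqref{eq:minimal} shows that at $z$,
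\[1-\rho\leq A_il_{1-i}+\frac15+K_0\sum_{j=0}^1A_iB_j(l_{1-i}+m_{1-j}).\]
Multiply by $l_i$ and take the expectation:
\[\frac\mu2\leq\langle l_i,l_{1-i}\rangle+K_0\sum_{j=0}^1\big(\langle l_i,B_jl_{1-i}\rangle+\langle l_i,B_jm_{1-j}\rangle\big).\]
In the first two kinds of inner product we may insert $A_iA_{1-i}$ before $l_{1-i}$. In the third we may replace $B_j$ by $B_jB_{1-j}$. So each of the five is at most $\mu^2+\lambda\mu$, and
\[\mu/2\leq(1+4K_0)(\mu+\lambda)\mu.\]
Both $\lambda$ and $\mu=O(e)$ are small, so $\mu=0$.
\end{proof}

\section{Bounding the dimension}\label{sec:dim}
We deduce Proposition~\ref{prop:dim} from an interpolation statement about linear actions. Let $W=\F^m$, viewed as row vectors. For $0\leq j\leq3$ and $1\leq i\leq d$, let $N_{j,i}$ be $m\times m$ matrices over $\F$ with $N_{j,i}N_{j,i'}=0$ for all $i,i'$. Put
\[u_j(x)=1+\sum_{i=1}^dx_i^{p^j}N_{j,i}.\]
Then $u_j(x)u_j(x')=u_j(x+x')$ over any commutative $\F$-algebra. For $a\in(\F^d)^4$ and $\xi\in\F^d$, let $a+_j\xi$ be the result of adding $\xi$ to the $j$-th component of $a$.

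\begin{lemma}\label{lem:interpolate}
For every $f:W\to\F$ there is $F:W\times(\F^d)^4\to\F$ such that $F(\cdot,0)=f$, and each function $\xi\mapsto F(wu_j(\xi),a+_j\xi)$ is a polynomial of degree at most $20dp^3$.
\end{lemma}

\begin{proof}
For a vector or matrix $Z$, write $Z^{(q)}$ for its entrywise $q$-th power. Let $x=(x_0,\dots,x_3)$ consist of four groups of $d$ variables. Put $y_j=x_j^{(q)}-x_j$ and
\[M(x)=u_0(y_0)u_1(y_1)u_2(y_2)u_3(y_3),\qquad R=\F[x,v]/\big(v^{(q)}-vM(x)\big),\]
where $v$ is a row of $m$ variables. For $(w,a)\in W\times(\F^d)^4$ and a type $j$, the substitution
\[\iota:\quad v\mapsto wu_j(\xi),\qquad x\mapsto a+_j\xi\]
defines a homomorphism $R\to\F[\xi_1,\dots,\xi_d]$. Indeed, $M$ becomes $u_j(\xi^{(q)}-\xi)$ and $v^{(q)}$ becomes $wu_j(\xi^{(q)})$. In particular, every element of $R$ is a function on $W\times(\F^d)^4$. We will find an element with the required values and degrees.

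\emph{Step 1: Taylor expansion.}
Let $\delta=(\delta_0,\dots,\delta_3)$ be $4d$ further variables. Put $\kappa=2q/(p-1)$. Give each variable in $x$ weight $1$ and each variable in $\delta$ weight $-\kappa$. The weight $\wt$ of a matrix of power series in $\delta$ is the supremum of the weights of its monomials. We claim that there is a matrix $h$ over $\F[x][[\delta]]$ with
\begin{equation}\label{eq:h}
h=M(x)\,h^{(q)}\,M(x+\delta)^{-1},\qquad h\equiv1\pmod\delta,\qquad\wt(h-1)\leq-\kappa.
\end{equation}
Iterate the right side of the first equation, starting from $h=1$. Each iteration multiplies the $\delta$-adic order of a difference by $q$, so the iterates converge. They are all congruent to $1$ modulo $\delta$. It remains to check that an iteration preserves the weight bound.

Put $\eta_j=\delta_j^{(q)}-\delta_j$ and $h_4=h^{(q)}$. For $j=3,2,1,0$ put
\[h_j=u_j(y_j)\,h_{j+1}\,u_j(-y_j)\,u_j(-\eta_j).\]
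Then $h_0$ is the next iterate. We show by downward induction that $\wt(h_j-1)\leq-\kappa p^j$. This holds for $j=4$ because $q=p^4$. The matrices $u_j(\pm y_j)$ have weight at most $qp^j$. So conjugating $h_{j+1}-1$ by $u_j(y_j)$ gives weight at most
\[2qp^j-\kappa p^{j+1}=-\kappa p^j.\]
Also $\wt(u_j(-\eta_j)-1)\leq-\kappa p^j$. This completes the induction and proves \eqref{eq:h}.

By \eqref{eq:h} we have $(vh)^{(q)}=vhM(x+\delta)$ in $R[[\delta]]$. Hence $x\mapsto x+\delta$, $v\mapsto vh$ defines a homomorphism $\tau:R\to R[[\delta]]$, with $\tau(\phi)\equiv\phi$ modulo $\delta$.

\emph{Step 2: Extracting a root.}
Represent $f$ by a polynomial $f(v)$. Let $Q\geq p^3\deg f$ be a power of $q$. Let $x^*$ be the product of the $(Q-1)$-th powers of all $4d$ variables in $x$, and define $\delta^*$ in the same way. For $\Psi\in R$, let $\partial\Psi$ be the coefficient of $\delta^*$ in $\tau(\Psi)$.

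We claim that $\partial\Psi$ is always a $Q$-th power in $R$. Iterating $v=v^{(q)}M^{-1}$ shows that $R$ is spanned over $\F[x]$ by $Q$-th powers. So we can write $\Psi=\sum_bx^b\psi_b^Q$, where all exponents in the multi-index $b$ are less than $Q$. Modulo the $Q$-th powers of the variables in $\delta$, we have $\tau(\psi_b^Q)\equiv\psi_b^Q$. The monomial $\delta^*$ occurs in $(x+\delta)^b$ only when $x^b=x^*$. Hence $\partial\Psi=\psi_b^Q$ for this $b$.

Choose $\phi\in R$ with $\phi^Q=\partial(x^*f(v))$, and let $F$ be the function it defines. At a point $(w,0)$, the series $\tau(x^*f(v))$ becomes $\delta^*f(wh)$. Its coefficient of $\delta^*$ is $f(w)$. Thus $F(w,0)=F(w,0)^Q=f(w)$.

\emph{Step 3: The degree.}
Apply $\iota$ to the coefficients of $\tau(x^*f(v))=(x+\delta)^*f(vh)$, and give each $\xi_i$ weight $1$. Only $d$ of the variables in $x$ become nonconstant, so the first factor has weight at most $dQ$. The image of $v$ has weight at most $p^3$, and the image of $h$ has weight at most $0$. So the second factor has weight at most $p^3\deg f\leq Q$. The monomial $\delta^*$ has weight at least $-4d\kappa Q$. Hence its coefficient $\iota(\phi)^Q$ has degree at most $(d+1+4d\kappa)Q$. Therefore
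\[\deg\iota(\phi)\leq d+1+\frac{8dp^4}{p-1}\leq20dp^3.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dim}]
Suppose a $p$-group $\Gamma$ acts linearly on a finite-dimensional $\F$-space $Z$. Then its invariants have dimension at least $\dim Z/|\Gamma|$. For a cyclic group of order $p$ with generator $\gamma$, this holds because $(\gamma-1)^p=0$. The general case follows along a composition series.

Let $W$ be the $\F$-space of all $(d+1)\times(d+1)$ matrices over $\F[t]/(\varphi)$. Let $u_0,u_1$ act by right multiplication by $b_0,b_1$, and let $u_2,u_3$ act by left multiplication by $b_2,b_3$. These maps have the form required by Lemma~\ref{lem:interpolate}, and they preserve the subset $G\subseteq W$.

Let $Z$ be the space of functions on $G\times(\F^d)^4$ that have degree at most $D$ along every map $\xi\mapsto(wu_j(\xi),a+_j\xi)$. By the lemma, restriction to $G\times\{0\}$ maps $Z$ onto $\F^G$. So $\dim Z\geq|G|$.

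The group $(\F^d)^4$ acts on $Z$ by translation. Its invariants are the functions on $G$ that lie in $\RM$ on every block. The group $T\times T$ acts on these by left and right multiplication, since conjugation by $T$ is linear on each block. Its invariants form $C_D$. Both groups are $p$-groups, and $|T|=q^{d(d-1)/2}$. Hence
\[\dim C_D\geq|G|\,q^{-4d}\,q^{-d(d-1)}=q^{-d(d+3)}|G|.\qedhere\]
\end{proof}

\end{document}
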